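\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\dv}{div}

\title{Braided traveling waves for the Gross--Pitaevskii equation}
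\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study traveling waves $u(x_1,x_2,x_3-C\tau)$ of the Gross--Pitaevskii equation
\[
i\p_\tau\psi+\Delta\psi+(1-|\psi|^2)\psi=0\quad\text{in }\R\times\R^3
\]
that are $2\pi/\e$-periodic in $x_3$ and have speed $C=c\e|\log\e|$. We prove that every nondegenerate periodic traveling wave of the Klein--Majda--Damodaran system describes, for small $\e$, the vortex set of such a solution. The number of filaments, their degrees $\pm1$ and the constant $c\in\R$ are arbitrary, and no symmetry is assumed. This was known for regular polygons of helices. Nondegeneracy can be weakened to a nontrivial Conley index, and an example shows that it cannot simply be dropped. For $c=0$ we obtain entire solutions of the Ginzburg--Landau equation that follow periodic orbits of the planar logarithmic $n$-body problem. The proof is a variational reduction in the three-dimensional energy space, in which the number of parameters grows like a power of $1/\e$.
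\end{abstract}

\maketitle

\section{Introduction}

This paper is about traveling waves of the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\p_\tau\psi+\Delta\psi+(1-|\psi|^2)\psi=0\quad\text{in }\R\times\R^3,
\end{equation}
the basic model of a superfluid. Write $x=(z,x_3)\in\C\times\R$. The function $\psi=u(z,x_3-C\tau)$ solves \eqref{GP} exactly when
\begin{equation}\label{TW}
S(u):=\Delta u+(1-|u|^2)u-iC\p_3u=0 .
\end{equation}
Throughout, $c\in\R$ is fixed, $\e>0$ is small, and
\[
L:=|\log\e|,\qquad h:=L^{-1/2},\qquad C:=c\,\e L .
\]
We look for solutions on $\Omega:=\C\times\T_\e$, where $\T_\e:=\R/\frac{2\pi}{\e}\mathbb Z$. We also put $\T:=\R/2\pi\mathbb Z$ and $\la a,b\ra:=\RE(a\bar b)$.

The simplest solutions with a vortex filament are the planar vortices $w_{\pm1}=\rho(r)e^{\pm i\theta}$, recalled in the Appendix. A single curved filament is expected to move by the binormal flow. Traveling rings were obtained in \cite{BOS} and traveling helices in \cite{Ch}. Recently del Pino, Juneman, Musso and Wei \cite{DJMW} constructed solutions that follow any smooth binormal flow of closed embedded curves on a compact time interval.

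For $n$ nearly parallel filaments with degrees $d_j\in\{\pm1\}$, the expected law is the system of Klein, Majda and Damodaran \cite{KMD},
\[
id_j\p_\tau\mathsf f_j+\p_t^2\mathsf f_j+2\sum_{k\ne j}d_jd_k\frac{\mathsf f_j-\mathsf f_k}{|\mathsf f_j-\mathsf f_k|^2}=0 ,
\]
where $t$ is the rescaled height. Its traveling waves $\mathsf f_j=f_j(t-c\tau)$ solve
\begin{equation}\label{KMD}
-f_j''+icd_jf_j'-2\sum_{k\ne j}d_jd_k\frac{f_j-f_k}{|f_j-f_k|^2}=0,\qquad j=1,\dots,n.
\end{equation}
We call $f\in H^2(\T;\C^n)$ a \emph{braid} if $f_j(t)\ne f_k(t)$ for all $t$ and $j\neq k$. The left side of \eqref{KMD} is the $L^2$-gradient $\nabla\W(f)$ of the action
\[
\W(f):=\int_\T\Big[\sum_j\Big(\frac12|f_j'|^2+\frac{cd_j}2\la if_j',f_j\ra\Big)-\sum_{j\ne k}d_jd_k\log|f_j-f_k|\Big]dt .
\]
A braid determines the curves
\begin{equation}\label{curves}
\Gamma_j(s):=(\gamma_j(s),s),\qquad \gamma_j(s):=\frac h\e f_j(\e s).
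\end{equation}
The natural question is which solutions of \eqref{KMD} give, through \eqref{curves}, the vortex set of a solution of \eqref{TW}.

For $c=0$ and $d_j=1$, del Pino and Kowalczyk \cite{DK} derived $\W$ from the Ginzburg--Landau energy, and Contreras and Jerrard \cite{CJ} obtained it as a $\Gamma$-limit. Jerrard and Smets \cite{JS} justified the time-dependent system for filaments of degree one in cylinders of bounded cross-section. Entire solutions were constructed by D\'avila, del Pino, Medina and Rodiac, in \cite{DDMR1} for $c=0$ and in \cite{DDMR2} for $c<1$. Their filaments form a regular polygon of helices, possibly around a straight filament of degree $-1$. Related constructions for a Ginzburg--Landau system and for the Euler equations are in \cite{DGY,GM,CW}. All these constructions use a screw symmetry to pass to a planar problem. As far as we know, the polygons of \cite{DDMR1,DDMR2} are the only solutions of \eqref{KMD} with $n\ge2$ for which the question has been answered.

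Here we treat general braids. In Section \ref{s2} we attach to $f$ an explicit function $U_f$, whose phase is given by the Biot--Savart law for the curves \eqref{curves}.

\begin{definition}\label{def1}
A solution $u$ of \eqref{TW} on $\Omega$ \emph{desingularizes} the braid $f$ if $f$ is a trigonometric polynomial of degree at most $\e^{-19/20}$ and, with $\beta$ real valued,
\[
u=e^{i\beta}(U_f+\omega),\qquad \|\omega\|_{H^1(\Omega)}+\|\nabla\beta\|_{L^2\cap L^3(\Omega)}\le\e^{1/3}.
\]
\end{definition}

The action is invariant under translations of $\C$. It is also invariant under the compact group of maps $\mathsf g=(\alpha,t_0,\mathsf p)$ given by $(\mathsf gf)_{\mathsf p(j)}(t)=e^{i\alpha}f_j(t-t_0)$, where $\mathsf p$ is a permutation preserving the degrees. For a closed subgroup $\Sigma$, \emph{which may be trivial}, let
\[
Y_\Sigma:=\Big\{f\in H^2(\T;\C^n):\ \mathsf gf=f\ \text{ for all }\mathsf g\in\Sigma,\quad \sum_j\int_\T f_j=0\Big\}.
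\]
A braid $f^0\in Y_\Sigma$ solving \eqref{KMD} is \emph{nondegenerate in $Y_\Sigma$} if every solution in $Y_\Sigma$ of the linearized system is a real linear combination of $if^0$ and $(f^0)'$. We write $D:=\sum_jd_j$.

\begin{theorem}\label{th1}
Let $n\ge1$, $d_1,\dots,d_n\in\{\pm1\}$ and $c\in\R$. Let $f^0$ be a solution of \eqref{KMD} which is nondegenerate in $Y_\Sigma$. There are $M,\e_0>0$ such that for every $0<\e<\e_0$ there is a smooth solution $u_\e$ of \eqref{TW} which desingularizes a braid $f_\e\in Y_\Sigma$ with
\[
\|f_\e-f^0\|_{H^2}\le M\frac{\log|\log\e|}{\sqrt{|\log\e|}} .
\]
With $\gamma_j,\Gamma_j$ associated with $f_\e$, the following hold.
\begin{enumerate}
\item[(i)] $\|u_\e-U_{f_\e}\|_{L^\infty}\le\e^{1/4}$, and
\[
u_\e=\prod_{j=1}^nw_{d_j}\big(z-\gamma_j(x_3)\big)+\varphi_\e,\qquad\|\varphi_\e\|_{L^\infty}\le\frac M{\sqrt{|\log\e|}}.
\]
\item[(ii)] The zero set of $u_\e$ consists of exactly $n$ smooth curves. The $j$-th has degree $d_j$ and lies within distance $M\e^{1/4}$ of $\Gamma_j$.
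\item[(iii)] $u_\e(z,x_3)(\bar z/|z|)^D\to1$ uniformly as $|z|\to\infty$, and $u_\e(e^{i\alpha}z,x_3+t_0/\e)=e^{iD\alpha}u_\e(z,x_3)$ for every $(\alpha,t_0,\mathsf p)\in\Sigma$.
\end{enumerate}
\end{theorem}

Nondegeneracy can be replaced by a topological condition. On the braids of $Y_\Sigma$, consider the gradient flow
\begin{equation}\label{flow}
\dot f=-(1-\p_t^2)^{-1}\nabla\W(f).
\end{equation}
Its vector field is minus the identity plus a compact map, so compact isolated invariant sets have a Conley index in the sense of \cite{Ry}.

\begin{theorem}\label{th2}
Let $\mathcal K\subset Y_\Sigma$ be a compact set of solutions of \eqref{KMD} which is an isolated invariant set of \eqref{flow} with nontrivial Conley index. For all small $\e$ there is a solution $u_\e$ of \eqref{TW} which desingularizes a braid $f_\e\in Y_\Sigma$ and satisfies {\rm(i)--(iii)}, and $\operatorname{dist}_{H^2}(f_\e,\mathcal K)\to0$ as $\e\to0$.
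\end{theorem}

One would like to have no hypothesis at all on the solution of \eqref{KMD}. That statement is false. Call a braid $f$ \emph{realized} if, along some sequence $\e\to0$, there are solutions of \eqref{TW} which desingularize braids $f_\e\to f$ in $H^2$.

\begin{theorem}\label{th3}
Every realized braid solves \eqref{KMD}. On the other hand, let $n=1$, $d_1=1$ and $c=k$, where $k$ is a large integer. Then $f(t)=k^{-1}e^{ikt}$ solves \eqref{KMD} and is not realized.
\end{theorem}

Theorem \ref{th3} concerns the class of solutions in Definition \ref{def1} and the exact speed $c\e|\log\e|$. We do not decide whether every solution of \eqref{KMD} is realized when $c$ may vary with $\e$.

The hypotheses of Theorems \ref{th1} and \ref{th2} can be checked in concrete cases.

\begin{corollary}\label{cor}
For all small $\e$, equation \eqref{TW} has solutions satisfying {\rm(i)--(iii)} whose braids approach the following.
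\begin{enumerate}
\item[(a)] For $c=0$, $n=2$ and $d_1=d_2=1$: the braid $(\zeta,-\zeta)$, where $\zeta$ is any one of infinitely many non-circular $2\pi$-periodic orbits of $\zeta''=-\zeta/|\zeta|^2$.
\item[(b)] For $|c|>1$, $d_1=1$ and $d_2=-1$: the vortex--antivortex double helix
\[
f_1=\frac{\sqrt{c^2-1}}{c-1}e^{it},\qquad f_2=\frac{\sqrt{c^2-1}}{c+1}e^{it}.
\]
These solutions have finite energy per period.
\item[(c)] For $c<1$, $n\geq2$ and all $d_j=1$: the set of helices $(a_je^{it})_j$ such that $(a_j)$ minimizes $\frac{1-c}2\sum|a_j|^2-\sum_{j\ne k}\log|a_j-a_k|$.
\item[(d)] For $c<1$: the polygons of helices of \cite[Theorems 1 and 2]{DDMR2}. In this case $\|\varphi_\e\|_{L^\infty}\le M/|\log\e|$.
\end{enumerate}
\end{corollary}

Part (a) gives entire solutions of the Ginzburg--Landau equation with braided filaments that are not helices. Part (b) reaches speeds $c>1$. The points in (c) are weighted Fekete points, which fill a disc as $n\to\infty$ \cite{ST}. Part (d) recovers the theorems of \cite{DDMR2}, including their error bound.

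We now describe the proof. The product of vortices used in \cite{DDMR1,DDMR2} has an error of size $1/|\log\e|$, which is handled there by separating even and odd angular modes. We use instead the Biot--Savart phase together with the planar vortex in each normal plane, as is done for one closed filament in \cite{DJMW}. The error is then of order $\e^{1/2}$, up to logarithms, in the dual of the energy space of the whole period cell. Hence neither symmetry nor weighted norms are needed. The form $e^{i\beta}(U+\omega)$ of the unknown is a variant of the additive-multiplicative perturbation of \cite{DKM} and of G\'erard's description of the energy space \cite{Ge}. Our renormalized energy and planar coercivity lemma are close to those of \cite{GPS}, and they rest on the nondegeneracy theorem of \cite{DFK}.

The main difficulty is that each filament can be displaced by an arbitrary function of $s$. We take the frequencies up to $\e^{-19/20}$ as parameters and penalize the corresponding displacements. A translation term is also added to the quadratic form in \cite{DJMW}. The higher frequencies are controlled by the energy along the filaments, at the cost of a small power of $\e$. The two ranges interact near the cut-off frequency, and a refined a priori estimate shows that this interaction is negligible. The gradient of the reduced energy is then close to $\nabla\W$, up to a Fourier multiplier of bounded ratio, and we conclude by a topological argument in the spirit of \cite{CZ}.

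Section \ref{s2} introduces the approximation and the energy, and Section \ref{s3} computes the error. Section \ref{s4} solves the penalized problem. In Section \ref{s5} we solve the reduced problem and prove the results above. The planar estimates are in the Appendix.

\section{Formulation of the problem}\label{s2}

\subsection{The filaments}
We fix
\[
\mu:=\e^{1/20},\qquad R:=\e^{-1/4},\qquad R_1:=\e^{-1/2}.
\]
Let $P$ be the projection onto the Fourier modes $|k|\le\mu/\e$ on $\T$. We use the same letter for the projection onto the frequencies $|\xi|\le\mu$ on $\T_\e$. In Sections \ref{s2}--\ref{s4}, $f$ belongs to the finite-dimensional open set
\[
\mathcal O:=\big\{f=Pf:\ \|f\|_{H^2}<M,\ \ |f_j-f_k|>1/M\text{ for }j\neq k\big\},
\]
where $M$ is fixed and $\e$ is small. Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $M,n,c$. We write $a\lessapprox b$ if $a\lesssim L^Nb$ for some fixed $N$. The symbol $\|\cdot\|_p$ denotes the $L^p$ norm on $\Omega$ or on $\T_\e$, and $\D_r$ is the disc of radius $r$. We fix a smooth function $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

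Let $m(s):=h\e+\sum_j\mathcal M|\gamma_j''|(s)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. By the maximal inequality and Bernstein's inequality,
\begin{equation}\label{m}
|\gamma_j|\lesssim h/\e,\qquad|\gamma_j'|\lesssim h,\qquad|\gamma_j''|\le m\lesssim(\mu\e)^{1/2},\qquad\|m\|_2\lesssim h\e^{1/2}.
\end{equation}
Let $r_j(x)$ be the distance to $\Gamma_j$ and $r:=\min_jr_j$. Since the slopes are $O(h)$,
\begin{equation}\label{dist}
r_j=|z-\gamma_j(x_3)|\,(1+O(h^2)).
\end{equation}
Let $\mathsf Q_j(s)$ be the rotation of least angle that sends $e_3$ to the unit tangent $\mathsf t_j(s)$ of $\Gamma_j$. Set
\[
X_j(y,s):=\Gamma_j(s)+\mathsf Q_j(s)(y,0),\qquad y\in\D_{3R_1},\quad s\in\T_\e .
\]
We have $mR_1\to0$ and $R_1\ll h/\e$. So the $X_j$ are diffeomorphisms onto the disjoint tubes $\{r_j<3R_1\}$, in which $|y|=r$. Write $y=re^{i\theta}$, and let $e_r,e_\theta$ be the polar unit vectors in the normal plane. Because $|\mathsf Q_j'|\lesssim m$, the Euclidean metric in these coordinates is $|dy|^2+|\Gamma_j'|^2ds^2+O(mr)$. The Jacobian is $J=|\Gamma_j'|+\mathsf t_j\cdot\mathsf Q_j'(y,0)$, and
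\begin{equation}\label{geom}
J=|\Gamma_j'|(1+O(mr)),\qquad\nabla r=e_r,\qquad\Delta r=\frac1r+O(m),\qquad\nabla\theta=\frac{e_\theta}r+O(m).
\end{equation}

\subsection{The approximation}
Define
\[
B:=\sum_jd_jB_j,\qquad B_j(x):=\frac12\int_\R\frac{\Gamma_j'(\sigma)\times(x-\Gamma_j(\sigma))}{|x-\Gamma_j(\sigma)|^3}\,d\sigma,\qquad\tilde B:=B-\frac C2e_3 .
\]
The field $B$ is divergence free. It is curl free off the curves, has circulation $2\pi d_j$ around $\Gamma_j$, and satisfies $|\nabla^kB|\lesssim r^{-1-k}$. For a large constant $M'$,
\begin{equation}\label{far}
B=D\nabla\arg z+O\Big(\frac h{\e|z|^2}\Big)\qquad\text{if }|z|\ge M'h/\e .
\end{equation}
To see this, write $\Gamma_j'=e_3+(\gamma_j',0)$. Compare the first contribution with that of the vertical axis, and integrate the second by parts in $\sigma$. In the same way, for fixed $\e$, all derivatives of $B$ and $\nabla B$ with respect to $f$ are $O(|z|^{-2})$.

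By \eqref{far}, the circulation of $B$ along distant vertical circles is zero. Hence $B=\nabla\Theta$, where $e^{i\Theta}$ is single valued on the complement of the curves in $\Omega$. We normalize it by requiring $e^{i\Theta}(\bar z/|z|)^D\to1$ as $|z|\to\infty$, and we define
\[
U=U_f:=\varrho\,e^{i\Theta},\qquad\varrho:=\chi(r/R_1)\rho(r)+\big(1-\chi(r/R_1)\big)\big(1-\tfrac12|B|^2\big).
\]
Then $|U|\le1$ and $|\nabla U|\lesssim(1+r)^{-1}$. In the $j$-th tube, for $r\le R_1$, we have $U=e^{i\vartheta}w_{d_j}(y)$ with $\vartheta:=\Theta-d_j\theta$. Finally we put $\eta:=1-\chi(r)$. The function $\eta U_f$ is smooth in $(f,x)$.

\subsection{Additive-multiplicative perturbation}
Let $\X$ be the space of pairs $\Phi=(\omega,\beta)$ with $\omega\in H^1(\Omega;\C)$, $\beta$ real and $\nabla\beta\in L^2\cap L^3(\Omega)$, where $\beta$ is taken modulo constants. Compactly supported smooth pairs are dense in $\X$, by Poincar\'e's inequality on large dyadic annuli. We write
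\[
u=e^{i\beta}(U+\omega),\qquad\|\Phi\|^2:=\|\omega\|_{H^1}^2+\|\nabla\beta\|_2^2 .
\]
With $e(u):=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2+\frac C2\la i\p_3u,u\ra$, define
\[
E(u):=\lim_{\varsigma\to\infty}\Big(\int_{\{|z|<\varsigma\}}e(u)-\frac{2\pi^2D^2}\e\log\varsigma\Big).
\]
For compactly supported variations $\dot u$ we have $dE(u)[\dot u]=-\int\la S(u),\dot u\ra$.

\begin{lemma}\label{lemE}
The energy $E$ is well defined. It is invariant under constant phases, translations, and rotations about $e_3$. The map $(f,\tilde\omega,\beta)\mapsto E(e^{i\beta}(\eta U_f+\tilde\omega))$ is smooth on $\mathcal O\times\X$. Moreover,
\[
E(u)=E(U)+E_1(\Phi)+\tfrac12q(\Phi)+N(\Phi).
\]
Here $E_1$ is linear and continuous, $N$ is the sum of a cubic and a quartic form bounded on $\X$ uniformly in $\e$, and
\begin{multline}\label{q}
q(\Phi)=\int_\Omega\Big[|\nabla\omega+iU\nabla\beta|^2+2\la\nabla U,i\omega\ra\cdot\nabla\beta-(1-\varrho^2)|\omega|^2+2\la U,\omega\ra^2\\
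+C\la i\p_3\omega,\omega\ra-2C\la U,\omega\ra\p_3\beta\Big].
\end{multline}
\end{lemma}

\begin{proof}
For large $|z|$ write $u=e^{iD\arg z}e^{i\beta'}(1+\omega')$, with $\beta'=\beta+\Theta-D\arg z$ and $\omega'=\varrho-1+e^{-i\Theta}\omega$. By \eqref{far}, the pair $(\omega',\nabla\beta')$ belongs to $H^1\times(L^2\cap L^3)$ in this region, and it depends smoothly on $(f,\omega,\beta)$. Expanding,
\[
e(u)=\frac{D^2}{2|z|^2}+\Big(D\nabla\arg z-\frac C2e_3\Big)\cdot\nabla(\beta'+\IM\omega')+e',
\]
where $e'$ is a continuous polynomial function of $(\omega',\nabla\beta')$ with values in $L^1$. The middle term has zero integral on every torus $\{|z|=\varsigma\}$. This proves existence and smoothness.

A horizontal translation changes $\{|z|<\varsigma\}$ by a union of vertical circles on which the $L^2$ norm of $1/|z|$ tends to zero. The $\p_3$ term integrates to zero on each such circle. So $E$ is translation invariant, and the other invariances are clear.

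Expanding $e(u)$ in $\Phi$ gives \eqref{q} and
\[
N(\Phi)=\int\la\nabla\omega+iU\nabla\beta,i\omega\ra\cdot\nabla\beta+\tfrac12|\omega|^2|\nabla\beta|^2+\la U,\omega\ra|\omega|^2+\tfrac14|\omega|^4-\tfrac C2|\omega|^2\p_3\beta .
\]
The bounds on $N$ follow from the embedding $H^1(\Omega)\subset L^2\cap L^6$, which is uniform in $\e$.
\end{proof}

A displacement of the filaments by $g\in H^1(\T_\e;\C^n)$ is represented by the pair
\[
Zg:=\big(-e^{i\vartheta}\chi(2r/R)\,g_j(s)\cdot\nabla w_{d_j}(y),\ 0\big)\qquad\text{in the $j$-th tube},
\]
extended by zero. Here $g_j\in\C$ is viewed as a vector of $\R^2$.

\section{Error estimates}\label{s3}

Let $\log|\p_t|$ be the Fourier multiplier on $\T$ with symbol $\log|k|$ for $k\neq0$, and $0$ for $k=0$. The force on the filaments turns out to be given by
\[
\F(f):=\nabla\W(f)+\frac1L\log|\p_t|\,f'' .
\]

\subsection{The Biot--Savart field near a filament}

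\begin{lemma}\label{lemBS}
There are $v_j:\T_\e\to\R^3$ with $|v_j|\lesssim Lm$ such that, in the $j$-th tube,
\begin{equation}\label{Bnear}
B=d_j\frac{e_\theta}r+v_j(s)+O\big(m(s)(1+|\log r|)\big).
\end{equation}
Let $b_j(s)\in\C$ consist of the first two components of $\mathsf Q_j^{-1}(v_j-\frac C2e_3)$. Then $|b_j|\lesssim Lm$ and
\begin{equation}\label{b}
\Big\|2\pi id_jb_j-\frac{\pi\e}h\F_j(f)(\e\,\cdot)\Big\|_2\lesssim h\e^{1/2}\log L .
\end{equation}
\end{lemma}

\begin{proof}
Fix $s$ and $k$. Let $B_k^s$ be the Biot--Savart field of the tangent line $\sigma\mapsto\Gamma_k(s)+\sigma\Gamma_k'(s)$. Subtracting the two integrands, with $\Gamma_k$ parametrized by $s+\sigma$, we write $B_k-B_k^s=\int_\R\mathsf d_k(x,\sigma)\,d\sigma$. Put
\[
\varpi(\sigma):=\max_k\sup_{|\sigma'|\le|\sigma|}|\gamma_k'(s+\sigma')-\gamma_k'(s)|\lesssim\min\{m(s)|\sigma|,h\}.
\]
Suppose that $x-\Gamma_k(s)$ has length $\delta$ and is either horizontal or normal to the curve. At the parameter $\sigma$, the curve and the line are at most $|\sigma|\varpi$ apart. Every point between them is at distance comparable to $\delta+|\sigma|$ from $x$. Therefore
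\begin{equation}\label{d}
|\mathsf d_k|+(\delta+|\sigma|)|\nabla_x\mathsf d_k|\lesssim\frac{\varpi(\sigma)}{(\delta+|\sigma|)^2}.
\end{equation}

\emph{Self-induction.} Let $k=j$ and $x=X_j(y,s)$, so that $B_j^s(x)=e_\theta/r$. The range $|\sigma|<1$ contributes $O(m\log(2+1/r))$. For $|\sigma|>1$, \eqref{d} gives
\[
|\mathsf d_j(x,\sigma)-\mathsf d_j(\Gamma_j(s),\sigma)|\lesssim m\min\{|\sigma|^{-1},r\sigma^{-2}\},
\]
whose integral is $O(m\log(2+r))$. Hence $B_j=e_\theta/r+v_j^0+O(m(1+|\log r|))$, where $v^0_j:=\int_{|\sigma|>1}\mathsf d_j(\Gamma_j(s),\sigma)\,d\sigma$.

The tangent line contributes nothing to $\mathsf d_j$ at its own point $\Gamma_j(s)$. Let
\[
\mathsf n:=\gamma_j(s)-\gamma_j(s+\sigma)+\sigma\gamma_j'(s+\sigma).
\]
The numerator of the integrand has horizontal part $i\mathsf n$ and vertical part $O(h|\mathsf n|)$. The denominator is $|\sigma|^3(1+O(h^2))$. Since $|\mathsf n|\le2|\sigma|\varpi$, splitting at $|\sigma|=1/\e$ gives $\int_{|\sigma|>1}|\mathsf n||\sigma|^{-3}\lesssim Lm$. As $h^2L=1$, we obtain
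\[
v_j^0=\Big(\frac i2\mathsf I\gamma_j+O(m),\ O(hLm)\Big),\qquad\mathsf I\gamma_j:=\int_{|\sigma|>1}\frac{\mathsf n}{|\sigma|^3}\,d\sigma=O(Lm).
\]
The operator $\mathsf I$ is the Fourier multiplier with symbol
\[
2\xi^2\int_{|\xi|}^\infty\frac{1-\cos\sigma-\sigma\sin\sigma}{\sigma^3}\,d\sigma=-\xi^2\log\frac1{|\xi|}+O(\xi^2),\qquad|\xi|\le1 .
\]
Since $Lh\e=\e/h$, the function $\mathsf I\gamma_j$ differs from $\frac\e h\big(f_j''-L^{-1}\log|\p_t|f_j''\big)(\e\,\cdot)$ by $O(\|m\|_2)$ in $L^2$.

\emph{Interaction.} Let $k\ne j$. In the $j$-th tube, $|B_k(x)-B_k(\Gamma_j(s))|\lesssim R_1(\e/h)^2\le m$. At $x=\Gamma_j(s)$ we have $\delta\simeq h/\e$, so \eqref{d} gives $|B_k-B_k^s|\lesssim m\log L$. The field of the line is explicit. Using $h^2\e/h\le m$ we find
\[
B_k(\Gamma_j(s))=\Big(i\frac{\gamma_j-\gamma_k}{|\gamma_j-\gamma_k|^2},\ O(\e)\Big)+O(m\log L).
\]

\emph{Conclusion.} Set $v_j:=d_jv_j^0+\sum_{k\ne j}d_kB_k(\Gamma_j(s))$. Then \eqref{Bnear} holds and $|v_j|\lesssim Lm$. For a vector $(v,v_3)\in\C\times\R$, the first two components of $\mathsf Q_j^{-1}(v,v_3)$ are $v-v_3\gamma_j'+O(h^2|v|+h^3|v_3|)$. Thus
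\[
b_j=\frac{id_j}2\mathsf I\gamma_j+i\sum_{k\ne j}d_k\frac{\gamma_j-\gamma_k}{|\gamma_j-\gamma_k|^2}+\frac C2\gamma_j'+O(m\log L).
\]
Since $C\gamma_j'=\frac\e h\,cf_j'(\e s)$, multiplication by $2\pi id_j$ gives \eqref{b}.
\end{proof}

In particular, by \eqref{geom} and \eqref{m},
\begin{equation}\label{vartheta}
|\nabla\vartheta|\lesssim m(L+|\log r|)\lesssim\e^{1/2}(1+|\log r|)\qquad\text{in the tubes}.
\end{equation}

\subsection{Size of the error}

\begin{proposition}\label{propE}
We have $|E_1(\Phi)|\lessapprox\e^{1/2}\|\Phi\|$. The extension of $E_1$ to pairs with $\|\Phi\|<\infty$ vanishes on $(i\zeta U,-\zeta)$ for every $\zeta\in H^1(\Omega;\R)$. Moreover $E_1(Zg)=\int_{\T_\e}\la F,g\ra\,ds$, where
\begin{equation}\label{F}
\Big\|F-\frac{\pi\e}h\F(f)(\e\,\cdot)\Big\|_2\lesssim h\e^{1/2}\log L .
\end{equation}
\end{proposition}

\begin{proof}
For smooth compactly supported pairs,
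\[
E_1(\Phi)=-\int\la S(U),\omega\ra+\int\varrho^2\tilde B\cdot\nabla\beta .
\]
Since $U$ is Lipschitz, $S(U)$ has no singular part on the curves. Since $\dv B=0$,
\[
e^{-i\Theta}S(U)=\Delta\varrho+\varrho\big(1-\varrho^2-|B|^2+CB\cdot e_3\big)+2i\nabla\varrho\cdot\tilde B .
\]

In the $j$-th tube, for $r\le R_1$, we use the equation of $\rho$, \eqref{geom} and \eqref{Bnear}. Put $v:=B-d_je_\theta/r$. By \eqref{m} we have $L^2m\lesssim(1+r)^{-1}$, so $|v|^2+|C||v|\lesssim m(1+\log^2r)/(1+r)$. Identifying $e_r,e_\theta$ with vectors of the $y$-plane, we get
\begin{equation}\label{SU}
\begin{aligned}
\RE\big(e^{-i\Theta}S(U)\big)&=-2d_j\frac\rho r\,b_j\cdot e_\theta+O\Big(m\frac{1+\log^2r}{1+r}\Big),\\
\IM\big(e^{-i\Theta}S(U)\big)&=2\rho'\,b_j\cdot e_r+O\big(m\rho'(1+|\log r|)\big).
\end{aligned}
\end{equation}

For $r\ge R_1$ we have $|\nabla\varrho|\lesssim r^{-3}$ and $|\Delta\varrho|\lesssim r^{-4}$. For $R_1\le r\le2R_1$ we also have $|B|^2=r^{-2}+O(Lm/r)$. Hence, for $r\ge R_1$,
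\[
|S(U)|\lesssim r^{-4}+|C|r^{-3}+|C||B\cdot e_3|+\frac{Lm}r\mathbf 1_{\{r\le2R_1\}} .
\]
By \eqref{dist}, $\int_{\{r>R_1\}}r^{-p}\lesssim\e^{-1}R_1^{2-p}$ for $p>2$. By \eqref{far} and $|B|\lesssim1/r$, the norm of $B\cdot e_3$ in $L^2(\{r>R_1\})$ is $\lessapprox\e^{-1/2}$. Together with \eqref{SU} and \eqref{m}, this gives $\|S(U)\|_2\lessapprox\e^{1/2}$.

For the term in $\beta$, define in the $j$-th tube
\[
G_0:=d_j\chi(r/R_1)(\rho^2-1)\frac{|\Gamma_j'|}J\frac{e_\theta}r .
\]
Integration in $\theta$ shows that $\int G_0\cdot\nabla\beta=0$. So $\int\varrho^2\tilde B\cdot\nabla\beta=\int G\cdot\nabla\beta$ with $G:=(\varrho^2-1)\tilde B-G_0$. We have $|G|\lessapprox m(1+|\log r|)(1+r)^{-2}$ for $r\le R_1$, and $|G|\lesssim r^{-3}+|C|r^{-2}$ for $r\ge R_1$. Hence $\|G\|_2\lessapprox\e^{1/2}$, and the first claim follows by density. The pair $(i\zeta U,-\zeta)$ produces the variation $\dot u=0$. This gives the second claim for $\zeta\in C_c^\infty$, and then for all $\zeta\in H^1$.

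Finally, $g\cdot\nabla w_d=e^{id\theta}\big(\rho'\,g\cdot e_r+id\frac\rho r\,g\cdot e_\theta\big)$. By \eqref{SU},
\begin{align*}
\la F_j,g\ra&=\int_\C\chi(2r/R)\la S(U),e^{i\vartheta}g\cdot\nabla w_{d_j}\ra J\,dy\\
&=\la id_jb_j,g\ra\int_\C\chi(2r/R)\frac{2\rho\rho'}rJ\,dy+O(m|g|).
\end{align*}
The last integral is $2\pi+O(h^2)$, and $h^2|b_j|\lesssim m$. So \eqref{F} follows from \eqref{b}.
\end{proof}

\begin{remark}\label{rem}\rm
The factor $\log L$ comes only from the interaction terms. Let $n=1$ and $\|f'\|_{L^\infty}\le2$. Once $\e$ is small, depending on $M$ and $c$, each remaining error above is at most an absolute multiple of $m+|c|h\e$, pointwise or in $L^2$. The right side of \eqref{F} may then be replaced by $M_0h\e^{1/2}(1+|c|+\|f''\|_{L^2})$, with $M_0$ an absolute constant.
\end{remark}

\subsection{Comparison with the product of vortices}

\begin{lemma}\label{lemprod}
We have $\big|U_f-\prod_jw_{d_j}(z-\gamma_j(x_3))\big|\lesssim h$. The bound improves to $h^2$ if $f_j=ae^{it}e^{2\pi ij/N}$ and $d_j=1$ for $1\le j\le N$, with $N\ge2$, with or without one more filament on the axis.
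\end{lemma}

\begin{proof}
By \eqref{dist} the moduli differ by $O(h^2)$. Let $\varphi:=\Theta-\sum_jd_j\arg(z-\gamma_j(x_3))$, normalized to vanish at infinity. By \eqref{far}, $|\varphi|\lesssim h$ for $|z|\ge1/\e$.

In the plane $x_3=s$, the angle around the tangent line to $\Gamma_j$ at $\Gamma_j(s)$ differs from $\arg(z-\gamma_j(s))$ by $O(h^2)$. So in this plane $\varphi=\tilde\varphi+O(h^2)$, where $|\nabla_z\tilde\varphi|\le\int|\sum_jd_j\mathsf d_j|\,d\sigma$. Since $H^2\subset C^{1,1/2}$, we have $\varpi\lesssim h(\e|\sigma|)^{1/2}$. Then \eqref{d} gives $|\nabla_z\tilde\varphi|\lesssim h(\e/r)^{1/2}$. The oscillation of $\varphi$ on $\{|z|\le1/\e\}$ is therefore $O(h)$, which proves the first claim.

For the polygons, $m\lesssim h\e$ and $\sum_jd_j\gamma_j\equiv0$. Where $\varsigma:=|z|+|\sigma|\ge M'h/\e$, expand the Biot--Savart integrand about the axis, in the variables $(\gamma/\varsigma,\gamma')$. The linear terms cancel in the sum over $j$. Hence
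\[
\Big|\sum_jd_j\mathsf d_j\Big|\lesssim\frac\varpi{\varsigma^2}\Big(\frac h{\e\varsigma}+h\Big).
\]
With \eqref{d}, this gives $|\nabla_z\tilde\varphi|\lesssim h\e\log(2+h/(\e r))$ for $|z|\le M'h/\e$, and $|\nabla_z\tilde\varphi|\lesssim h^2/|z|$ beyond. So $\varphi$ oscillates by $O(h^2)$ on that disc and on every larger circle. We may assume $a>0$. Then $\varphi$ is odd under $(z,x_3)\mapsto(\bar z,-x_3)$, so it vanishes for $x_3=0$ and real $z\ge M'h/\e$. Thus $|\varphi|\lesssim h^2$ in the plane $x_3=0$, and everywhere by screw symmetry.
\end{proof}

\section{A penalized problem}\label{s4}

We measure the displacement of the $j$-th filament by the moment
\[
a_j(u,f)(s):=\alpha_0\int_\C\chi(|y|)\,y\,|u(X_j(y,s))|^2dy,\qquad\alpha_0:=-\Big(\int_\C\chi\,r\rho\rho'\,dy\Big)^{-1}.
\]
Since $|U|$ is radial in the tubes,
\begin{equation}\label{a}
a(u,f)=\sa(\Phi)+O_{L^2}(\|\omega\|_4^2),\qquad\sa_j(\Phi):=2\alpha_0\int_\C\chi\,y\,\la U,\omega\ra\,dy,
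\end{equation}
and the remainder is quadratic in $\omega$. The choice of $\alpha_0$ gives $\sa(Zg)=g$.

The representation $u=e^{i\beta}(U+\omega)$ is redundant, and we remove the redundancy as follows. Let $\Pi$ be the Fourier projection on $\Omega$ onto $\{|\xi|\le\xi_0\}$. In the tubes,
\[
\int_{\{r<2\}}\zeta^2\lesssim\int_{\{2<r<3\}}\zeta^2+\int|\nabla\zeta|^2 .
\]
So we can fix $\xi_0>0$, independent of $\e$, such that
\begin{equation}\label{unc}
\int_\Omega\eta\varrho^2\zeta^2\gtrsim\|\zeta\|_2^2\qquad\text{whenever }\zeta=\Pi\zeta\in L^2 .
\end{equation}
Let $\mathcal H:=\{\Phi\in\X:\Pi\nabla\beta=\nabla\beta\}$. It is a Hilbert space for $\|\cdot\|$, and on it $\|\nabla\beta\|_{L^3\cap L^\infty}\lesssim\|\Phi\|$. On $\mathcal H$ we define
\[
I_f(\Phi):=E(u)+\frac12\|Pa(u,f)\|_2^2+\frac12\|p(\Phi)\|_2^2,\qquad p(\Phi):=\Pi\la i\eta U,\omega\ra .
\]
The goal of this section is to prove the next two propositions.

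\begin{proposition}\label{prop1}
For $f\in\mathcal O$, the functional $I_f$ has a unique critical point $\Phi_f$ in the ball $\{\|\Phi\|\le\e^{1/4}\}$. It satisfies $\|\Phi_f\|\lessapprox\e^{2/5}$ and $p(\Phi_f)=0$. The corresponding function $u_f$ solves
\begin{equation}\label{proj}
S(u_f)=2\Lambda u_f,\qquad\Lambda:=\alpha_0\chi(r)\frac{\la\lambda_j(s),y\ra}J\ \text{ in the $j$-th tube},
\end{equation}
where $\Lambda=0$ outside the tubes and $\lambda:=Pa(u_f,f)$. Moreover,
\begin{equation}\label{lambda}
\|\lambda+PF\|_2\lesssim\e^{1/2}\log L .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop2}
The function $\E(f):=\frac\e\pi I_f(\Phi_f)$ is smooth on $\mathcal O$. It is invariant under the translations and the maps $\mathsf g$, as long as these keep $f$ in $\mathcal O$. Its $L^2(\T)$-gradient satisfies
\begin{equation}\label{grad}
\|\nabla\E(f)-P\F(f)\|_{L^2(\T)}\lesssim h\log L .
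\end{equation}
If $\nabla\E(f)=0$, then $S(u_f)=0$.
\end{proposition}

\subsection{A priori estimates}
Given $\Phi=(\omega,\beta)$, put $\phi:=\omega+i\beta U$ and $\psi=\psi_1+i\psi_2:=\phi/U$. In each tube, let $\bar\psi_2(s)$ be the mean of $\psi_2\circ X_j(\cdot,s)$ over $\{1<|y|<2\}$. We define a canonical representative $\Phi^*=(\omega^*,\beta^*)$ of $\phi$ by
\begin{equation}\label{star}
\beta^*:=\eta\psi_2+(1-\eta)\bar\psi_2,\qquad\omega^*:=\phi-i\beta^*U .
\end{equation}
By Poincar\'e's inequality in $\D_2$, the function $\zeta:=\beta^*-\beta$ satisfies $\|\zeta\|_{H^1}\lesssim\|\Phi\|$. Also $\Phi-\Phi^*=(i\zeta U,-\zeta)$. Hence
\begin{equation}\label{gauge}
\|\Phi^*\|\lesssim\|\Phi\|,\qquad E_1(\Phi^*)=E_1(\Phi).
\end{equation}

In the $j$-th tube, write $\hat\omega:=(e^{-i\vartheta}\omega)\circ X_j$, $\hat\beta:=\beta\circ X_j$, $\hat\Phi:=(\hat\omega,\hat\beta)$ and $\hat\phi:=\hat\omega+i\hat\beta w_{d_j}$. The energy along the filaments is
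\[
T(\Phi):=\sum_j\int_{\T_\e}\int_{\D_R}|\p_s\hat\phi|^2\,dy\,ds .
\]
We have $\sa_j(\Phi)=2\alpha_0\int\chi\,y\la w_{d_j},\hat\phi\ra\,dy$ and $\int_{\D_R}|\nabla w_1|^2\lesssim L$. Therefore
\begin{equation}\label{T}
\|\p_s\sa(\Phi)\|_2^2\lesssim T(\Phi)\lesssim\|\Phi\|^2,\qquad T(Zg)\lesssim L\|g'\|_2^2,\qquad\|Zg\|^2\lesssim L\|g\|_{H^1}^2 .
\end{equation}

\begin{lemma}\label{lemq}
There is $\kappa>0$ such that for all $\Phi\in\X$ and $g\in H^1(\T_\e;\C^n)$, with $\Phi^\perp:=\Phi-Z\sa(\Phi)$,
\begin{gather}
q(\Phi)\ge\kappa\Big(T(\Phi)+\frac1L\|(\Phi^\perp)^*\|^2\Big)-\frac{\e^{1/4}}\kappa\|\Phi\|^2,\label{q1}\\
|q(\Phi,Zg)|\lesssim\sqrt L\Big(T(\Phi)^{1/2}\|g'\|_2+\e^{1/4}\|\Phi\|\,\|g\|_{H^1}\Big).\label{q2}
\end{gather}
If $\Phi\in\mathcal H$, then
\begin{equation}\label{q3}
q(\Phi)+\|P\sa(\Phi)\|_2^2+\|p(\Phi)\|_2^2\gtrsim\mu^2L^{-1}\|\Phi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
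The terms of \eqref{q} that contain $C$ are $O(\e L)\|\Phi\|^2$.

In $\{r\ge R\}$ we have $|\nabla U|+|1-\varrho|\lesssim1/R=\e^{1/4}$ and $\Phi^*=(U\psi_1,\psi_2)$. There the integrand of $q$ equals
\[
|\nabla\psi|^2+2\psi_1^2+O(\e^{1/4})\big(|\omega|^2+|\nabla\omega|^2+|\nabla\beta|^2\big).
\]
Up to $O(\e^{1/4})\|\Phi\|^2$, this part of $q$ therefore controls the part of $\|\Phi^*\|^2$ coming from $\{r\ge R\}$. In this region $\Phi^\perp=\Phi$.

In $\{r<R\}$ the metric is $|dy|^2+|\Gamma_j'|^2ds^2+O(\e^{1/4})$. By \eqref{vartheta} and the Sobolev inequality in each normal disc, the norm of $\omega\nabla\vartheta$ in $L^2(\{r<R\})$ is $\lessapprox\e^{1/2}\|\omega\|_{H^1}$. Also $w_{d_j}(y)$ does not depend on $s$. So the part of the bilinear form $q(\Phi,\Phi')$ coming from $\{r<R\}$ is
\begin{equation}\label{model}
\sum_j\int_{\T_\e}\Big[|\Gamma_j'|\,q_R\big(\hat\Phi(s),\hat\Phi'(s)\big)+\frac1{|\Gamma_j'|}\int_{\D_R}\la\p_s\hat\phi,\p_s\hat\phi'\ra\,dy\Big]ds+O(\e^{1/4})\|\Phi\|\|\Phi'\|,
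\end{equation}
where $q_R$ is the planar form \eqref{qR}. Now \eqref{q2} follows from \eqref{A2} and \eqref{T}.

For \eqref{q1}, apply \eqref{A1} for each $s$. This controls $(\Phi^\perp)^*$ in the tubes, except for its $s$-derivatives. Differentiating \eqref{star} in $s$, we see that their squared $L^2$ norms are bounded by a multiple of
\[
T(\Phi^\perp)\lesssim T(\Phi)+L\|\p_s\sa(\Phi)\|_2^2\lesssim L\,T(\Phi).
\]
This proves \eqref{q1}.

Let $\Phi\in\mathcal H$ and $\zeta=\beta^*-\beta$. Since $(1-\Pi)\nabla\zeta=(1-\Pi)\nabla\beta^*$, we have $\|(1-\Pi)\zeta\|_{H^1}\lesssim\|\Phi^*\|$. Also $p(\Phi)=\Pi\la i\eta U,\omega^*\ra+\Pi(\eta\varrho^2\zeta)$. Testing this identity with $\Pi\zeta$ and using \eqref{unc} gives $\|\Pi\zeta\|_2\lesssim\|\Phi^*\|+\|p(\Phi)\|_2$. Hence
\[
\|\Phi\|\lesssim\|\Phi^*\|+\|p(\Phi)\|_2\lesssim\|(\Phi^\perp)^*\|+\sqrt L\|\sa(\Phi)\|_{H^1}+\|p(\Phi)\|_2 .
\]
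By \eqref{T}, $\|\sa(\Phi)\|_{H^1}\lesssim\|P\sa(\Phi)\|_2+\mu^{-1}T(\Phi)^{1/2}$. Then \eqref{q3} follows from \eqref{q1}, because $L\mu^{-2}\e^{1/4}\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}
\emph{Step 1: existence.} By Lemma \ref{lemE} and \eqref{a}, $I_f$ is a polynomial of degree four on $\mathcal H$. Its linear part is $E_1$, and its quadratic part is one half of the left side of \eqref{q3}. Its cubic and quartic parts are bounded uniformly in $\e$. Since $\e^{1/4}\ll\mu^2/L$, the Hessian of $I_f$ is $\gtrsim\mu^2/L$ throughout the ball $\{\|\Phi\|\le\e^{1/4}\}$. So $I_f$ has a unique minimizer $\Phi=\Phi_f$ in this ball. By Proposition \ref{propE},
\[
\|\Phi\|\lessapprox\e^{1/2}\mu^{-2}=\e^{2/5}.
\]
The minimizer is thus interior, and by convexity it is the only critical point in the ball.

\emph{Step 2: the equation.} Let $p=p(\Phi)$. The direction $(-ip(U+\omega),p)$ belongs to $\mathcal H$ and does not change $u$ to first order. The derivative of $I_f$ in this direction comes only from the last term. Hence
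\[
\int\eta\big(\varrho^2+\la U,\omega\ra\big)p^2=0 .
\]
By \eqref{unc} and Bernstein's inequality, $\|p\|_2^2\lesssim\|\omega\|_2\|p\|_4^2\lesssim\|\omega\|_2\|p\|_2^2$. Therefore $p=0$. Varying $\omega$ alone now gives \eqref{proj}.

\emph{Step 3: a refined bound on $T(\Phi)$.} Write $\sa=\sa(\Phi)$. The identity $dI_f(\Phi)[\Phi]=0$, together with \eqref{q1} and $\|\Phi\|\le\e^{1/4}$, gives
\[
T(\Phi)+\frac1L\|(\Phi^\perp)^*\|^2+\|P\sa\|_2^2\lesssim|E_1(\Phi)|+\e^{1/4}\|\Phi\|^2 .
\]
The last term is at most $\e$. By \eqref{gauge}, $E_1(\Phi)=E_1((\Phi^\perp)^*)+\int\la F,\sa\ra$. By \eqref{T}, $\|(1-P)\sa\|_2\lesssim\mu^{-1}T(\Phi)^{1/2}$. So, for a fixed $N_0$,
\[
|E_1(\Phi)|\lesssim L^{N_0}\e^{1/2}\|(\Phi^\perp)^*\|+\|F\|_2\|P\sa\|_2+\mu^{-1}\|(1-P)F\|_2\,T(\Phi)^{1/2}.
\]
By \eqref{F}, $\|F\|_2\lesssim\e^{1/2}/h$. The linear terms of $\F(f)$ are annihilated by $1-P$, and the interaction term is bounded in $H^1(\T)$. Hence $\|(1-P)\F(f)\|_{L^2(\T)}\lesssim\e/\mu$, and \eqref{F} yields $\|(1-P)F\|_2\lesssim h\e^{1/2}\log L$. By Young's inequality,
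\begin{equation}\label{refined}
\mu\,T(\Phi)^{1/2}\lesssim\|(1-P)F\|_2+\mu L^{N_0+1}\e^{1/2}\lesssim h\e^{1/2}\log L .
\end{equation}

\emph{Step 4: the multiplier.} Let $g=Pg$, so that $\|g'\|_2\le\mu\|g\|_2$. We have $dI_f(\Phi)[Zg]=0$, $\sa(Zg)=g$ and $p=0$. Thus
\[
\int\la F+\lambda,g\ra=-q(\Phi,Zg)+O\big(\|\Phi\|^2\|Zg\|\big).
\]
By \eqref{q2}, \eqref{T} and \eqref{refined}, the right side is bounded by a multiple of
\[
\sqrt L\,\big(h\e^{1/2}\log L+\e^{1/4}\|\Phi\|\big)\|g\|_2\lesssim\e^{1/2}\log L\,\|g\|_2 .
\]
This is \eqref{lambda}. \qed

\subsection{Proof of Proposition \ref{prop2}}
Use the variable $\tilde\omega:=\omega+(1-\eta)U_f$. Then $u=e^{i\beta}(\eta U_f+\tilde\omega)$ and $p=\Pi\la i\eta U_f,\tilde\omega\ra$. Each of the finitely many Fourier coefficients of $Pa$ is the integral of $|u|^2$ against a compactly supported function that is smooth in $(f,x)$. With Lemma \ref{lemE}, this shows that $I_f$ is smooth in $(f,\tilde\omega,\beta)\in\mathcal O\times\mathcal H$.

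The map $f\mapsto(1-\eta)U_f\in H^1$ is continuous by dominated convergence, because $|\nabla U_f|\lesssim1$. The implicit function theorem and the uniqueness in Proposition \ref{prop1} then show that the critical point $(\tilde\omega_f,\beta_f)$ is smooth in $f$. So $\E$ is smooth.

The symmetries of $\W$ correspond to rigid motions of $\Omega$. Every object in our construction is equivariant under these motions, up to a constant phase. By uniqueness the same is true of $u_f$, and $\E$ is invariant.

Let $\dot f=P\dot f$ and $g(s):=\frac h\e\dot f(\e s)$. Then $d\E(f)[\dot f]$ is $\e/\pi$ times the derivative of $I_f$ in $f$ at fixed $(\tilde\omega,\beta)$. The term $\frac12\|p\|_2^2$ does not contribute, since $p=0$.

The variation $\dot u=e^{i\beta}\p_f(\eta U_f)$ does not contribute either. Indeed, it has the form $e^{i\beta}(\dot\omega+i\dot\beta(U+\omega))$ with $(\dot\omega,\dot\beta)\in\X$, where $\dot\beta=\p_f\Theta=O(1/|z|)$ for large $|z|$. By \eqref{proj}, the functional $E+\frac12\|Pa\|_2^2$ is stationary at $u_f$ in all compactly supported directions. By density it is stationary in all directions of $\X$.

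Only the dependence of $a$ on $f$ at fixed $u$ remains:
\[
d\E(f)[\dot f]=\frac\e\pi\int\la\lambda,\dot a\ra\,ds,\qquad\dot a_j=\alpha_0\int_\C\chi\,y\,\nabla|u_f|^2\cdot\dot X_j\,dy,\qquad\dot X_j=(g_j,0)+O(|g_j'||y|).
\]
Write $|u_f|^2=\rho(r)^2+2\la U,\omega\ra+|\omega|^2$. The first term contributes $-g_j+O(h^2|g_j|+|g_j'|)$ to $\dot a_j$. The others contribute $O(\|\omega\|_{H^1}\|g\|_{W^{1,\infty}})$ in $L^2(\T_\e)$, by the trace bound $\sup_s\|\hat\omega(\cdot,s)\|_{L^2(\D_2)}\lesssim\|\omega\|_{H^1}$. Since $g=Pg$, we have $\|g\|_{W^{1,\infty}}\lesssim\|g\|_2$ and $\|g'\|_2\le\mu\|g\|_2$. Therefore
\[
\|\dot a+g\|_2\lesssim h^2\|g\|_2 .
\]
If $\nabla\E(f)=0$, the choice $g=\lambda$ gives $\lambda=0$, and so $S(u_f)=0$. Finally, \eqref{grad} follows from \eqref{lambda}, \eqref{F} and $\|g\|_2=h\e^{-3/2}\|\dot f\|_{L^2(\T)}$. \qed

\section{Solving the reduced problem: proofs of the theorems}\label{s5}

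We first describe the solutions given by critical points of $\E$.

\begin{lemma}\label{leminf}
Let $f\in\mathcal O\cap Y_\Sigma$ and $\nabla\E(f)=0$. After multiplication by a constant phase, $u_f$ desingularizes $f$ and satisfies {\rm(i)--(iii)}.
\end{lemma}

\begin{proof}
By Propositions \ref{prop1} and \ref{prop2}, $u=u_f$ desingularizes $f$. It is bounded in $H^1$ on unit balls, so elliptic regularity shows that it is smooth and bounded in $C^2$, uniformly in $\e$. Hence $\omega=e^{-i\beta}u-U$ is uniformly Lipschitz. It follows that $\omega\to0$ at infinity and that $\|\omega\|_\infty\lesssim\|\omega\|_6^{2/3}\lessapprox\e^{4/15}$.

To bound $\beta$, denote by a bar the average in $x_3$. Since $\beta$ is band-limited, the Cauchy--Schwarz inequality shows that the Fourier transform of $\beta-\bar\beta$ is integrable, with norm $\lesssim\|\nabla\beta\|_2$.

The equation gives $\dv\la iu,\nabla u\ra=\frac C2\p_3|u|^2$. Here $\la iu,\nabla u\ra=B+\nabla(\beta+\omega^\circ)+G_1$, where $\omega^\circ:=\la iU,\omega\ra$ and
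\[
G_1:=(\varrho^2-1)B+2\la i\omega,\nabla U\ra+\la i\omega,\nabla\omega\ra+(|U+\omega|^2-1)\nabla\beta,\qquad\|G_1\|_{3/2}\lesssim\e^{-1}.
\]
Averaging gives $\Delta(\bar\beta+\bar\omega^\circ)=-\dv\bar G_1$ in $\R^2$. Hence
\[
|\xi|^{-1}|\widehat{\nabla\bar\beta}|\le|\xi|^{-1}|\widehat{\bar G_1}|+|\widehat{\bar\omega^\circ}| .
\]
By the Hausdorff--Young and H\"older inequalities, the integral of the right side over $\{|\xi|<\e^6\}$ is $O(\e)$. The integral of the left side over $\{\e^6<|\xi|\le\xi_0\}$ is $\lesssim\sqrt L\|\nabla\beta\|_2$. After subtracting a constant, we conclude that $\beta\to0$ at infinity and $\|\beta\|_\infty\lessapprox\e^{2/5}$.

Together with Lemma \ref{lemprod}, this proves (i) and the limit in (iii). The symmetry in (iii) holds up to a constant phase by the equivariance of $u_f$, and the limit determines that phase.

By (i), all zeros of $u$ lie in $\{r\lesssim\e^{1/4}\}$. By (i) and \eqref{vartheta}, the function $u\circ X_j(\cdot,s)$ is uniformly close on $\D_1$ to a unimodular multiple of $w_{d_j}$. By interpolation with the $C^2$ bound, it is also close in $C^1$. So it has exactly one zero in $\D_1$, which is nondegenerate and has degree $d_j$. The implicit function theorem gives (ii).
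\end{proof}

Write $Y=Y_\Sigma$. Let $\mathcal N'\subset Y$ be a bounded open set of braids on which $|f_j-f_k|$ is bounded below for $j\neq k$. For large $M$ and small $\e$ we have $P\mathcal N'\subset\mathcal O$.

Let $A:=1-\p_t^2$. Let $A_\e$ be the multiplier with symbol $1+k^2(1-\log|k|/L)$ for $0<|k|\le\mu/\e$, and $1+k^2$ for the other $k$. Then $A/20\le A_\e\le A$. We can write
\[
\nabla\W(f)=Af-\mathcal G(f),\qquad\F(Pf)=A_\e Pf-\mathcal G(Pf),
\]
where $\mathcal G$ is smooth, bounded and Lipschitz from $\mathcal N'$ to $H^1$. Define
\[
\mathcal T_0(f):=A^{-1}\mathcal G(f),\qquad\mathcal T_\e(f):=Pf-A_\e^{-1}\nabla\E(Pf).
\]
By invariance of $\W$ and $\E$, these maps send $\mathcal N'$ into $Y$. They are smooth and have relatively compact range.

The norm of $A_\e^{-1}-A^{-1}$ from $H^1$ to $H^2$ is $O(1/L)$. Also $\|P\mathcal G(Pf)-\mathcal G(f)\|_{L^2}\lesssim\e/\mu$. So \eqref{grad} gives
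\begin{equation}\label{close}
\sup_{\mathcal N'}\|\mathcal T_\e-\mathcal T_0\|_{H^2}\lesssim h\log L .
\end{equation}
Moreover, $A_\e(f-\mathcal T_\e(f))$ is the $L^2$-gradient of
\[
\tilde\E(f):=\E(Pf)+\tfrac12\|(1-P)f\|_{H^1}^2 .
\]
A fixed point of $\mathcal T_\e$ satisfies $f=Pf$ and $\nabla\E(f)=0$. By Lemma \ref{leminf}, it only remains to find such a fixed point.

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\mathcal N'$ be a small ball around $f^0$. The operator $\mathcal L:=\mathrm{Id}-d\mathcal T_0(f^0)$ on $Y$ is Fredholm of index zero, and it is symmetric for the $H^1$ product. Its kernel consists of the functions $\mathsf Xf^0$, where $\mathsf X=\alpha i+\alpha'\p_t$ with $\alpha,\alpha'\in\R$. Let $Y_1$ be the $H^1$-orthogonal complement of the kernel in $Y$, and let $\Pi_1$ be the corresponding projection. Then $\mathcal L$ is invertible on $Y_1$.

The map
\[
g\mapsto\mathcal L^{-1}\Pi_1\big[\mathcal T_\e(f^0+g)-\mathcal T_0(f^0)-d\mathcal T_0(f^0)g\big]
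\]
is continuous and compact on a small ball of $Y_1$. By \eqref{close} its norm is $\lesssim h\log L+\|g\|_{H^2}^2$. Schauder's theorem gives a fixed point with $\|g\|_{H^2}\lesssim h\log L$.

For $f=f^0+g$ we then have $f-\mathcal T_\e(f)=\mathsf Xf^0$ for some $\mathsf X$. We may choose $\mathsf X$ with $|\alpha|+|\alpha'|\lesssim\|\mathsf Xf^0\|_{H^1}$. The function $\tilde\E$ is invariant under rotations and shifts of $t$. Hence
\[
0=d\tilde\E(f)[\mathsf Xf]=\int_\T\la A_\e\mathsf Xf^0,\mathsf Xf^0+\mathsf Xg\ra\ge\Big(\frac1{20}-O(\|g\|_{H^2})\Big)\|\mathsf Xf^0\|_{H^1}^2 .
\]
Therefore $\mathsf Xf^0=0$, and $f$ is a fixed point of $\mathcal T_\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We use the continuation theorem of \cite[Chapter I, \S12]{Ry}, which reads as follows. Let $\pi_l\to\pi_0$ be local semiflows on a metric space. Let $\mathcal N$ be a closed isolating neighborhood for $\pi_0$ in which none of them blows up. Assume that the endpoints of orbit segments of $\pi_{l_i}$ lying in $\mathcal N$ have a convergent subsequence whenever their lengths tend to infinity and $l_i$ is constant or tends to infinity. Then, for large $l$, $\mathcal N$ is an isolating neighborhood for $\pi_l$ with the same Conley index. If this index is nontrivial, the maximal invariant set in $\mathcal N$ is nonempty and compact.

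Choose a closed isolating neighborhood $\mathcal N$ of $\mathcal K$, and a set $\mathcal N'$ as above containing a uniform neighborhood of $\mathcal N$. Consider the flows $\dot f=-f+\mathcal T_\e(f)$ along any sequence $\e\to0$. By \eqref{close} and Gronwall's lemma they converge to \eqref{flow}. Their vector fields are bounded, so they do not blow up in $\mathcal N$. We have
\[
f(\tau)=e^{-\tau}f(0)+\int_0^\tau e^{\tau'-\tau}\mathcal T_\e(f(\tau'))\,d\tau' .
\]
The compactness assumption follows from this formula, the relative compactness of the ranges of $\mathcal T_\e$ and $\mathcal T_0$, and \eqref{close}.

So for small $\e$ the flow has a nonempty compact invariant set in $\mathcal N$. The function $\tilde\E$ decreases strictly along nonconstant orbits. Its minimum on this set is therefore attained at a fixed point $f_\e$ of $\mathcal T_\e$. By \eqref{close} and compactness, every sequence of such points with $\e\to0$ has a subsequence converging to a fixed point of $\mathcal T_0$ in $\mathcal N$. That point belongs to $\mathcal K$.
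\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Suppose that $u_\e$ desingularizes $f_\e$ and that $f_\e\to f$ in $H^2$. Then $f_\e\in\mathcal O$ for some $M$. Fix a trigonometric polynomial $g_0$ and put $g(s)=g_0(\e s)$. Then $\|g\|_{H^1}\lesssim\e^{-1/2}$ and $\|g'\|_2\lesssim\e^{1/2}$. Since $u_\e$ solves \eqref{TW},
\[
0=\int\la F,g\ra+q(\Phi,Zg)+dN(\Phi)[Zg].
\]
By \eqref{q2}, \eqref{T} and $\|\Phi\|_\X\lesssim\e^{1/3}$, the last two terms are $\lessapprox\e^{1/12}$. Then \eqref{F} gives
\[
\int_\T\la\F(f_\e),g_0\ra=O\Big(\frac{\log L}L\Big).
\]
In the limit, $\int\la\nabla\W(f),g_0\ra=0$. So $f$ solves \eqref{KMD}.

Now let $n=d_1=1$, $c=k$ and $f=k^{-1}e^{ikt}$, which clearly solves \eqref{KMD}. Suppose that it is realized, and take $g_0=e^{ikt}$. For small $\e$ we have $\|f_\e'\|_{L^\infty}\le2$ and $\|f_\e''\|_{L^2}\le3k$. By Remark \ref{rem}, the argument above gives $|\int\la\F(f_\e),g_0\ra|\le M_1k/L$ with an absolute constant $M_1$. On the other hand, $\F$ is linear and $c=k$, so
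\[
\int_\T\la\F(f_\e),g_0\ra=-\frac{k^2\log k}L\int_\T\la f_\e,e^{ikt}\ra=-\frac{2\pi k\log k}L(1+o(1)).
\]
This is a contradiction if $2\pi\log k>M_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Let $\Sigma$ be generated by $(f_1,f_2)\mapsto(-f_2,-f_1)$. On $Y_\Sigma=\{(\zeta,-\zeta)\}$, the system \eqref{KMD} is $\zeta''=-\zeta/|\zeta|^2$. Consider the orbit with $\zeta(0)=r_0>0$ and $\zeta'(0)=iv$, where $v>1$. It satisfies $\zeta(t+t_1)=e^{i\Xi}\zeta(t)$. By scaling, the radial period has the form $t_1=r_0t_*(v)$. The angle is
\[
\Xi(v)=2\int_{\sigma_-}^1\frac{d\sigma}{\sqrt{1-\sigma^2+2v^{-2}\log\sigma}},
\]
where $\sigma_-<1$ is the other zero of the radicand. The functions $t_*$ and $\Xi$ are analytic. Small oscillations about the circular orbit give $\Xi\to\sqrt2\,\pi$ as $v\to1$. The radicand is concave, which allows us to pass to the limit $v\to\infty$ and obtain $\Xi\to\pi$. Hence there are infinitely many $v$ with $\Xi(v)\in2\pi\mathbb Q$ and $\Xi'(v)\ne0$.

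For such a $v$, choose an integer $l\geq1$ with $l\Xi\in2\pi\mathbb Z$, and then $r_0$ with $lt_1=2\pi$. A variation of $(r_0,v)$ gives a solution $\delta\zeta$ of the linearized equation with
\[
\delta\zeta(t+2\pi)-\delta\zeta(t)=l\,(i\zeta\,\delta\Xi-\zeta'\,\delta t_1).
\]
The functions $i\zeta$ and $\zeta'$ are linearly independent, and the map $(r_0,v)\mapsto(t_1,\Xi)$ has nonzero Jacobian. So no nonzero variation gives a periodic solution. These variations, together with $i\zeta$ and $\zeta'$, span the four-dimensional space of solutions. Thus $(\zeta,-\zeta)$ is nondegenerate in $Y_\Sigma$, and Theorem \ref{th1} applies.

(b) Let $\Sigma$ be the group of screw motions $f\mapsto e^{i\alpha}f(\cdot-\alpha)$. Then $Y_\Sigma=\{(a_je^{it})_j\}$, and
\[
\frac{\W}{2\pi}=\Big|\frac{1-c}2a_1+\frac{1+c}2a_2\Big|^2+\frac{1-c^2}4|a_1-a_2|^2+2\log|a_1-a_2| .
\]
For $|c|>1$ the critical points form one nondegenerate circle. On it the first term vanishes and $|a_1-a_2|=2/\sqrt{c^2-1}$. Theorem \ref{th1} applies. The energy per period is finite by \eqref{far}, because $D=0$.

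(c) Take the same $\Sigma$. Then $\W/2\pi$ is the function in the statement. It is real analytic and has compact sublevel sets in the open set of braids. So its minimum is an isolated critical value. A slightly higher sublevel set is a positively invariant isolating neighborhood of the set $\mathcal K$ of minimizers. Its exit set is empty, so the index is nontrivial. Theorem \ref{th2} applies.

(d) Add to the screw motions the rotation by $2\pi/N$, composed with the cyclic relabeling of $N$ filaments of degree one. Then $Y_\Sigma$ consists of the polygons $f_j=ae^{it}e^{2\pi ij/N}$. An additional filament of degree $-1$ is forced to lie on the axis. Up to a constant,
\[
\W=2\pi N\Big(\frac{1-c}2|a|^2-\nu\log|a|\Big),
\]
where $\nu=N-1$ without the central filament and $\nu=N-3$ with it. If $\nu>0$, the circle $|a|^2=\nu/(1-c)$ is nondegenerate. Theorem \ref{th1} gives the solutions, and Lemma \ref{lemprod} gives the bound on $\varphi_\e$.
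\end{proof}

\appendix
\section{The standard vortex and its linearized operator}

The vortex $w=w_1=\rho(r)e^{i\theta}$ is a smooth solution of $\Delta w+(1-|w|^2)w=0$ in $\R^2$, and $w_{-1}=\bar w$. By \cite{CEQ,HH}, we have $\rho(0)=0$ and $\rho'>0$ on $[0,\infty)$. As $r\to\infty$,
\[
\rho=1-\frac1{2r^2}+O(r^{-4}),\qquad\rho'=O(r^{-3}),\qquad\rho''=O(r^{-4}).
\]
Let
\[
\mathcal B_R(\phi):=\int_{\D_R}|\nabla\phi|^2-(1-\rho^2)|\phi|^2+2\la w,\phi\ra^2 .
\]
We use the following theorem of del Pino, Felmer and Kowalczyk.

\begin{lemma}[\cite{DFK}]\label{DFK}
If $\int_{\R^2}|\nabla\phi|^2+(1-\rho^2)|\phi|^2+\la w,\phi\ra^2<\infty$, then $\mathcal B_\infty(\phi)\ge0$. Equality holds only if $\phi=g\cdot\nabla w$ for some $g\in\R^2$.
\end{lemma}

In this appendix $R$ is any large radius. For $\Phi=(\omega,\beta)\in H^1(\D_R;\C\times\R)$, let
\begin{equation}\label{qR}
q_R(\Phi):=\int_{\D_R}|\nabla\omega+iw\nabla\beta|^2+2\la\nabla w,i\omega\ra\cdot\nabla\beta-(1-\rho^2)|\omega|^2+2\la w,\omega\ra^2 ,
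\end{equation}
and $\|\Phi\|_R^2:=\|\omega\|_{H^1(\D_R)}^2+\|\nabla\beta\|_{L^2(\D_R)}^2$. Define $\phi$, $\psi$ and $\Phi^*$ as in \eqref{star}, with $w$ in place of $U$. Put $[\phi]_R:=\|\Phi^*\|_R$, so that $[\phi]_R\lesssim\|\Phi\|_R$. Finally let
\[
\sa(\phi):=2\alpha_0\int\chi\,y\la w,\phi\ra\,dy,\qquad Z_Rg:=-\chi(2r/R)\,g\cdot\nabla w .
\]
The next lemma also holds for $w_{-1}$, by complex conjugation.

\begin{lemma}
There is $\kappa>0$ such that for all large $R$, all $\Phi$ and all $g\in\R^2$,
\begin{gather}
q_R(\Phi)\ge\kappa\,[\phi-Z_R\sa(\phi)]_R^2-\frac1{\kappa R}\|\Phi\|_R^2,\label{A1}\\
|q_R(\Phi,(Z_Rg,0))|\le\frac1{\kappa R}|g|\,\|\Phi\|_R .\label{A2}
\end{gather}
\end{lemma}

\begin{proof}
The form $q_R$ is the second derivative at $t=0$ of the Ginzburg--Landau energy in $\D_R$ along
\[
e^{it\beta}(w+t\omega)=w+t\phi+\tfrac{t^2}2(2i\beta\omega-\beta^2w)+O(t^3).
\]
The first variation of this energy at $w$ is the boundary term $\int_{\p\D_R}\la\p_rw,\cdot\ra$. Therefore
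\begin{equation}\label{bdry}
q_R(\Phi)=q_R^*(\phi)+\rho\rho'(R)\int_{\p\D_R}\Big(\IM\frac\omega w\Big)^2,\qquad q_R^*(\phi):=\mathcal B_R(\phi)-\rho\rho'(R)\int_{\p\D_R}\psi_2^2 .
\end{equation}
In particular $q_R(\Phi)\ge q_R^*(\phi)=q_R(\Phi^*)$, and $|q_R^*(\phi,\phi')|\lesssim[\phi]_R[\phi']_R$. For $r\ge2$, the integrand of $q_R(\Phi^*)$ is $(1+O(1/r))(|\nabla\psi|^2+2\psi_1^2)$. So there is $R_0$ such that
\begin{equation}\label{mono}
q_R^*(\phi)-q_{R'}^*(\phi)\gtrsim[\phi]_R^2-[\phi]_{R'}^2\qquad\text{for }R\ge R'\ge R_0 .
\end{equation}

\emph{Step 1: if $R$ is large and $\sa(\phi)=0$, then $q_R^*(\phi)\gtrsim[\phi]_R^2$.} Otherwise there are $R_l\to\infty$ and $\phi_l$ with $\sa(\phi_l)=0$, $[\phi_l]_{R_l}=1$ and $\limsup q_{R_l}^*(\phi_l)\le0$. Adding a real multiple of $iw$, we may assume that $\bar\psi_2=0$ for each $\phi_l$. Then a subsequence converges weakly in $H^1_{\rm loc}$ to some $\phi$ with $[\phi]_\infty\le1$, $\sa(\phi)=0$ and $\bar\psi_2=0$. For fixed $R'$, the form $q^*_{R'}$ is the Dirichlet integral plus compact terms. By \eqref{mono} and lower semicontinuity, $q_{R'}^*(\phi)\le0$ for every $R'\ge R_0$.

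Write $\phi=\phi^\sharp+ib(r)w$, where $b$ is the angular mean of $\psi_2$. The two parts are orthogonal for $q^*_{R'}$, and an integration by parts gives
\[
q_{R'}^*(\phi)=q_{R'}^*(\phi^\sharp)+\int_{\D_{R'}}\rho^2(b')^2 .
\]
Poincar\'e's inequality on circles gives $\int_{\{r>2\}}(\psi_2-b)^2r^{-2}<\infty$. So Lemma \ref{DFK} applies to $\phi^\sharp$, and the boundary term in $q^*_{R'}(\phi^\sharp)$ tends to zero along a sequence $R'\to\infty$. We obtain $\mathcal B_\infty(\phi^\sharp)+\int\rho^2(b')^2\le0$. Hence $b$ is constant and $\phi^\sharp=g\cdot\nabla w$. The conditions $\sa(\phi)=0$ and $\bar\psi_2=0$ then force $\phi=0$.

By compactness, $q_{R_0}^*(\phi_l)=\|\phi_l\|_{H^1(\D_{R_0})}^2+o(1)\gtrsim[\phi_l]_{R_0}^2-o(1)$. With \eqref{mono} this gives $\liminf q_{R_l}^*(\phi_l)>0$, a contradiction.

\emph{Step 2: the translations.} The function $g\cdot\nabla w=w\psi^g$, where $\psi^g=\frac{\rho'}\rho\,g\cdot e_r+\frac ir\,g\cdot e_\theta$, solves the linearized equation. Hence
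\[
q_R^*(g\cdot\nabla w,\phi)=\int_{\p\D_R}\rho^2\la\p_r\psi^g,\psi\ra+\rho\rho'\psi_1^g\psi_1=\int_{\p\D_R}O(R^{-4}|g|)\,\psi_1-\frac{\rho^2}{R^2}(g\cdot e_\theta)\,\psi_2 .
\]
The function $g\cdot e_\theta$ has mean zero. By the trace and Poincar\'e inequalities on $\D_R\setminus\D_{R/2}$, the right side is $O(R^{-1}|g|[\phi]_R)$. Also $[g\cdot\nabla w+Z_Rg]_R\lesssim|g|/R$. Therefore
\begin{equation}\label{kernel}
|q_R^*(Z_Rg,\phi)|\lesssim R^{-1}|g|[\phi]_R .
\end{equation}
Since $Z_Rg$ vanishes on $\p\D_R$, the polarized form of \eqref{bdry} gives \eqref{A2}.

Finally let $\phi^\perp:=\phi-Z_R\sa(\phi)$. Then $\sa(\phi^\perp)=0$ and $|\sa(\phi)|+[\phi^\perp]_R\lesssim[\phi]_R$. We have
\[
q_R^*(\phi)=q_R^*(\phi^\perp)+q_R^*\big(Z_R\sa(\phi),\phi+\phi^\perp\big).
\]
Step 1 and \eqref{kernel} now give \eqref{A1}.
\end{proof}

\end{document}
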